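\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[round,sort]{natbib}
\usepackage{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title{Beyond pointwise asymptotics: Honest confidence intervals for discrete and continuous optimal transport, and their critical dimensions}
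\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct confidence intervals for the optimal transport cost and for linear functionals of the optimal plan that are valid at every sample size and for every pair of marginals on given bounded domains in $\RR^d$. The marginals may be discrete, continuous or singular, and the optimal plan need not be unique. We also determine how short such intervals can be. For finitely supported marginals with a unique plan, our interval has length of order $n^{-1/2}$. At a smooth transport problem, the optimal length is $n^{-1/2}\vee n^{-4/d}$ for the cost and $n^{-1/2}\vee n^{-2/d}$ for a generic functional of the plan, up to a factor $(\log n)^{1/4}$ for the plan when $d=4$. Low-dimensional problems pay nothing for the guarantee: a universally valid interval can agree asymptotically with the efficient Gaussian interval if and only if $d\le7$ for the cost, and if and only if $d\le3$ for the plan. The construction uses the data to certify a bound on the bias of a linear estimator. The lower bounds hold at each individual smooth problem. They come from discrete problems with about $n^2$ atoms, which cannot be told apart from the smooth one but whose solutions lock onto a different matching.
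\end{abstract}

\section{Introduction}\label{sec:intro}
In many uses of optimal transport, the quantity reported is an average against the optimal plan. Examples include transition rates between cell populations \citep{schiebinger} and measures of colocalization between proteins \citep{tameling}. These averages are computed from samples, and attaching reliable error bars to them is a central task of statistical optimal transport \citep{bmw25}.

Let $\mu$ and $\nu$ be probability measures on compact sets $\cX,\cY\subset\RR^d$, and let $\Pi^\star(\mu,\nu)$ be the set of solutions of
\begin{equation}\label{eq:ot}
\min_\pi\int c\,d\pi\qquad\text{s.t. $\pi$ has marginals $\mu$ and $\nu$.}
\end{equation}
We observe independent samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$. For a given test function $\eta$, the target of inference is
\[
\theta(\pi)=\int\eta\,d\pi,\qquad\pi\in\Pi^\star(\mu,\nu).
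\]
The choice $\eta=c$ gives the transport cost.

For finitely supported marginals, \citet{lbn25} combine penalization with Richardson extrapolation to obtain Gaussian limits centered at the true plan. They ask whether such inference can be extended to continuous marginals. Their guarantee is \emph{pointwise}: the marginals are held fixed as $n\to\infty$, and the sample size at which coverage sets in depends on them. The limit theorems available for continuous marginals are pointwise as well, and rest on smoothness conditions that the data cannot confirm. A practitioner therefore does not know whether either theory applies. We study the guarantee that removes this difficulty.

\begin{definition}\label{def:honest}
Fix $\alpha\in(0,1/2)$. A data-dependent interval $I_n$ is \emph{honest} if, for every $n$ and all probability measures $\mu$ on $\cX$ and $\nu$ on $\cY$,
\[
\PP_{\mu,\nu}\big(\theta(\pi)\in I_n\text{ for all }\pi\in\Pi^\star(\mu,\nu)\big)\ge1-\alpha .
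\]
\end{definition}

No honest interval is short everywhere, since $\Pi^\star(\mu,\nu)$ may be large. The question is how short it can be when the marginals happen to be well behaved.

An example shows the obstacle. Let $\mu=\nu$ be uniform on the unit ball, with $d\ge3$, $c(x,y)=|x-y|^2$ and $\eta(x,y)=x_1y_2-x_2y_1$. The optimal plan leaves all mass in place, so $\theta=0$. Now draw $N$ points from $\mu$, and compare this cloud with a copy rotated in the $(x_1,x_2)$-plane through a small multiple of $N^{-1/d}$. Most points are closer to their own copy than to any other point, and the optimal plan follows the rotation. Thus $\theta$ is of order $N^{-1/d}$. If $N\gg n^2$, however, samples of size $n$ from the two clouds look like samples from the ball. An honest interval must allow for a rotation that it cannot detect, and so has length at least of order $n^{-2/d}$. The non-smoothness of the discrete linear program limits inference even when the true marginals are continuous.

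Our results show that this mechanism gives the exact limits of honest inference. In Section~\ref{sec:prelim} we define \emph{regular} pairs of marginals. For the quadratic cost on uniformly convex domains, these are the pairs with smooth positive densities. At a regular pair, the test function has an \emph{order} $k\in\{1,2\}$. A generic test function has order $1$ when $d\ge2$, and the cost has order $2$. Table~\ref{tab:main} summarizes Theorems~\ref{thm:honest}--\ref{thm:gauss} and~\ref{thm:lower}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
True marginals & Length of honest interval & Honest and efficient Gaussian\\
\hline
Finite support, unique plan & $O(n^{-1/2})$ & if the plan is non-degenerate\\
Regular, $k=1$ (generic $\eta$) & $\asymp n^{-1/2}\vee n^{-2/d}$ & if and only if $d\le3$\\
Regular, $k=2$ (e.g.\ $\eta=c$) & $\asymp n^{-1/2}\vee n^{-4/d}$ & if and only if $d\le7$\\
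\hline
\end{tabular}
\caption{Main results. In each column a single procedure attains all three rows, without knowing which row applies. For $k=1$ and $d=4$, the upper bound has an extra factor $(\log n)^{1/4}$. The lower bounds and the last column require a positive asymptotic variance; for $k=2$, the lower bounds also require a nonzero quadratic term in~\eqref{eq:eta}, which is automatic for $\eta=c$.}
\label{tab:main}
\end{table}

Below the critical dimension $4k$, we therefore obtain efficient Gaussian inference centered at the true value for continuous marginals, together with a finite-sample guarantee that survives the failure of every regularity condition. At or above the critical dimension, no method can deliver both.

Section~\ref{sec:hidden} explains the role of the sample size $n^2$ and motivates the procedure, and Section~\ref{sec:prelim} gives the definitions. Section~\ref{sec:expansion} contains a deterministic expansion of the plan under rough perturbations. We build a confidence set for the marginals in Section~\ref{sec:set} and the interval in Section~\ref{sec:interval}. Lower bounds appear in Section~\ref{sec:lower}, and proofs are collected in the appendix.

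\subsection{Prior work}
On finite spaces, limit laws are known for the cost \citep{sm18}, the plan \citep{kmz22} and the entropic plan \citep{ktm20}, and \citet{lbn25} obtain centered Gaussian limits for the unregularized plan. \citet{hp12} show that non-differentiable functionals admit no regular estimators, so Gaussian limits of this kind cannot in general be locally uniform. \citet{hss22} construct asymptotic confidence sets for solutions of finite-dimensional programs by inverting the optimality conditions.

For continuous marginals, there are central limit theorems for the cost \citep{dbl19,hkms24,mbnw24}, for smoothed maps \citep{mbnw23}, and, with a known source measure, for potentials \citep{gms26} and scalar functionals \citep{kono26}. The last three works describe the limit through a linearized Monge--Amp\`ere equation, which we also use. None of these results gives coverage uniformly over all marginals.

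Honest intervals for the cost can be derived from worst-case bounds on the plug-in estimator. For the quadratic cost and $d\ge5$ they have length $n^{-2/d}$, which is optimal in the worst case up to logarithms \citep{mnw24}; see also \citet{nwr22} and \citet{kw26}. Our interval has the square of this length, or the parametric length, at every regular pair. The closest precedent for our goal is \citet{mbw22}, who give finite-sample intervals of adaptive length for the \emph{sliced} Wasserstein distance, using one-dimensional quantiles. \citet{jls23} use weak duality to obtain one-sided bounds that remain valid when the estimated potentials are wrong. We are not aware of earlier honest intervals of optimal length for the unsliced cost or plan in dimension $d\ge2$.

Several of our tools are classical. Estimating the error of a pilot from held-out data is the standard route to adaptive confidence balls \citep{jll03,cl06,rvdv06}. Affine estimators with an allowance for worst-case bias go back to \citet{donoho94} and \citet{ak18}, and maximizing over a confidence set for a nuisance parameter to \citet{bb94}. \citet{rw00} give exact intervals for a bounded mean with efficient length. Heat smoothing followed by a negative Sobolev bound is the method of \citet{ast19} and \citet{peyre18}, and stability of plans through quadratic growth appears in \citet{gigli11} and \citet{mbnw24}. The birthday argument of Section~\ref{sec:hidden} is familiar from distribution-free regression \citep{barber20,lb21}, and the exponent $2/d$ from Wasserstein identity testing \citep{doba11}.

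\subsection{Notation}
``Smooth'' means the restriction of a $C^\infty$ function on Euclidean space. We identify a density with its measure, write $(a\oplus b)(x,y)=a(x)+b(y)$, and let $W_2$ be the quadratic Wasserstein distance. The length of an interval is $|I|$, and $q_\alpha$ is defined by $\PP(|Z|>q_\alpha)=\alpha$ for $Z\sim\mathcal N(0,1)$. Constants $C$ may change from line to line. They may depend on $\cX,\cY,c,\eta,\alpha$ and the true pair $(\mu,\nu)$, but the procedure does not use them. Stars mark quantities that depend on the true pair.

\section{The problem of hidden atoms}\label{sec:hidden}
A sample of size $n$ cannot reveal whether a distribution is continuous or has many more than $n^2$ atoms. With two samples, the atoms of the two marginals can moreover be arranged jointly in any way.

\begin{proposition}\label{prop:birthday}
Let $\gamma$ be any coupling of $\mu$ and $\nu$. Draw $N$ independent pairs from $\gamma$, and let $\mu^N,\nu^N$ be the marginals of their empirical measure. Let $\bar\PP$ be the law of the data obtained by first drawing $(\mu^N,\nu^N)$ and then sampling $n$ points from each. Then $\|\bar\PP-\PP_{\mu,\nu}\|_{\mathrm{TV}}\le2n^2/N$.
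\end{proposition}
\begin{proof}
The data are obtained from $2n$ independent uniform indices in $\{1,\dots,N\}$. Given that the indices are distinct, the data have law $\PP_{\mu,\nu}$. A repetition has probability at most $\binom{2n}{2}/N$.
\end{proof}

Thus nothing can be certified below the spatial scale $N^{-1/d}\asymp n^{-2/d}$. This is much finer than the distance $n^{-1/d}$ between sample points, which governs the plug-in estimator.

\subsection{Designing our scheme}
For any functions $a$ and $b$, and any plan $\pi$ with marginals $\mu$ and $\nu$,
\begin{equation}\label{eq:split}
\theta(\pi)=\int a\,d\mu+\int b\,d\nu+\int(\eta-a\oplus b)\,d\pi .
\end{equation}
The first two terms are means, for which exact inference is easy. The last term is the bias of the linear estimator defined by $(a,b)$. We will not estimate this bias. We will bound it over a confidence set for the marginals, and then choose $(a,b)$ to make the resulting interval as short as possible.

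The success of this scheme depends on the confidence set. It must be valid for all marginals. Yet at a smooth truth, it should contain only measures that are smooth down to the scale $n^{-2/d}$. In particular, it should \emph{exclude} the empirical measure. We achieve this with U-statistics, which measure how often distinct observations fall close together.

\section{Technical preliminaries}\label{sec:prelim}
\subsection{Assumption on the transport problem}
\begin{assumption}\label{ass}
The sets $\cX$ and $\cY$ are closures of bounded connected open subsets of $\RR^d$ with smooth boundaries. The functions $c$ and $\eta$ are smooth on $\cX\times\cY$.
\end{assumption}
This assumption is in force throughout, and concerns only known objects. Honesty and the results for finite supports use only the continuity of $c$ and $\eta$. The remaining definitions describe the marginals at which we evaluate the length.

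\subsection{Regular pairs}
\begin{definition}
The pair $(\mu,\nu)$ is \emph{regular} if $\mu$ and $\nu$ have smooth positive densities $f$ on $\cX$ and $g$ on $\cY$, and there are a smooth diffeomorphism $T:\cX\to\cY$ with $T_\#\mu=\nu$, smooth functions $\phi,\psi$, and $\kappa>0$ such that $D=c-\phi\oplus\psi$ satisfies
\[
D(x,Tx)=0,\qquad D(x,y)\ge\kappa|y-Tx|^2\qquad(x\in\cX,\ y\in\cY).
\]
\end{definition}
The unique optimal plan is then $\pi^\star=(\mathrm{id},T)_\#\mu$, and we write $\theta^\star=\theta(\pi^\star)$. If $c(x,y)=|x-y|^2$ and the domains are uniformly convex, every pair of smooth positive densities is regular \citep{caffarelli96,urbas97}.

The gradient of $D$ vanishes on the graph of $T$, so
\begin{equation}\label{eq:D}
D(x,Tz)=\tfrac12(z-x)^\top H(x)(z-x)+O(|z-x|^3)
\end{equation}
for a smooth, uniformly positive definite matrix field $H$. Let $e(x)$ be the gradient of $z\mapsto\eta(x,Tz)$ at $z=x$. Solving a Neumann problem for $\zeta$ gives smooth $\zeta$ and $\xi$ such that
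\begin{equation}\label{eq:helmholtz}
e=\nabla\zeta+H\xi,\qquad\dv(f\xi)=0,\qquad\xi\text{ is tangent to }\partial\cX .
\end{equation}
Set $a^\star(x)=\eta(x,Tx)-\zeta(x)$ and $b^\star=\zeta\circ T^{-1}$. By Taylor's theorem, there is a smooth symmetric matrix field $B$ with
\begin{equation}\label{eq:eta}
(\eta-a^\star\oplus b^\star)(x,Tz)=\xi(x)^\top H(x)(z-x)+\tfrac12(z-x)^\top B(x)(z-x)+O(|z-x|^3).
\end{equation}

\begin{definition}
The \emph{order} of $\eta$ at a regular pair is $k=1$ if $\xi\not\equiv0$, and $k=2$ if $\xi\equiv0$.
\end{definition}
The order is $2$ exactly when $e$ is a gradient. For $\eta=c$, we may take $a^\star=\phi$ and $b^\star=\psi$, so that $k=2$ and $B=H$. A product $\eta(x,y)=h_1(x)h_2(y)$ has order $1$ unless $\nabla h_1$ and $\nabla(h_2\circ T)$ are everywhere parallel.

\subsection{Finite pairs and Gaussian intervals}
We call $(\mu,\nu)$ a \emph{finite pair} if both supports are finite and the optimal plan $\pi^\star$ is unique. The supports are not known to the statistician. A finite pair is \emph{non-degenerate} if the support of $\pi^\star$ is a spanning tree of the complete bipartite graph on the two supports. In that case, we let $a^\star,b^\star$ be continuous functions with $a^\star\oplus b^\star=\eta$ on this tree.

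At a regular pair or a non-degenerate finite pair, $\theta^\star=\int a^\star d\mu+\int b^\star d\nu$. We put
\[
\sigma^2=\Var_\mu a^\star+\Var_\nu b^\star,\qquad S_n=\frac1{\sqrt n}\sum_{i=1}^n\big(a^\star(X_i)+b^\star(Y_i)-\theta^\star\big).
\]
After centering, $a^\star$ and $b^\star$ are the influence functions of $\theta$, and $\sigma^2$ is the nonparametric efficiency bound. For regular pairs this follows from Theorem~\ref{thm:expansion}.

\begin{definition}
A sequence of intervals is \emph{efficient Gaussian} at $(\mu,\nu)$ if its endpoints are $\theta^\star+n^{-1/2}(S_n\pm q_\alpha\sigma)+o_p(n^{-1/2})$ under $\PP_{\mu,\nu}$.
\end{definition}

\section{Expansion of the optimal plan under rough perturbations}\label{sec:expansion}
We need to control the last term of~\eqref{eq:split} for marginals that are close to a regular pair but otherwise arbitrary. The next result separates the perturbation into a smooth part of size $\epsilon$ and a rough part of size $\rho$.

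\begin{theorem}\label{thm:expansion}
Let $(\mu,\nu)$ be regular. There are $\epsilon_0>0$ and $C$ with the following property. Let $\delta_1$ on $\cX$ and $\delta_2$ on $\cY$ be smooth functions with integral zero and $\|\delta_i\|_{C^1}\le\epsilon\le\epsilon_0$. Let $\mu',\nu'$ be any probability measures on $\cX,\cY$ with
\[
W_2(\mu',f+\delta_1)+W_2(\nu',g+\delta_2)\le\rho .
\]
Then every $\pi'\in\Pi^\star(\mu',\nu')$ satisfies $W_2(\pi',\pi^\star)\le C(\rho+\epsilon)$ and
\[
\Big|\int(\eta-a^\star\oplus b^\star)\,d\pi'\Big|\le
\begin{cases}
C(\rho+\epsilon^{3/2})&\text{in general},\\
C(\rho^2+\epsilon^2)&\text{if $k=2$, or if $\mu'=\mu$}.
\end{cases}
\]
\end{theorem}
A smooth perturbation moves the plan in a direction orthogonal to $\xi$, so the linear term of~\eqref{eq:eta} nearly integrates to zero. A rough perturbation need not, as the rotating cloud shows. This is why $\rho$ enters at first order when $k=1$.

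\section{A confidence set for the marginals}\label{sec:set}
Fix $\tau\in(0,1/4]$, and put $m=\lceil\tau n\rceil$, $n'=n-2m$ and $\beta=\tau\alpha/13$. Split each sample into three blocks of sizes $m$, $m$ and $n'$. If $m<2$ or $n'<1$, we report the trivial interval $[\min\eta,\max\eta]$. We describe the set for $\mu$; the set for $\nu$ is built in the same way. Let
\[
t=n^{-4/d},\qquad\Lambda=n^{1/(40d)} .
\]

\paragraph{Pilot.} Let $(p_l)$ be an orthonormal basis in $L^2(\cX)$ of the polynomials of degree at most $\Lambda^{1/(2d)}$. From the first block, compute $\hat f=\frac1m\sum_{i\le m}\sum_lp_l(X_i)p_l$. This function integrates to one but may take negative values. Let $A$ be the set of points in the first block.

\paragraph{Certificates.} Let $0<\lambda_1\le\lambda_2\le\cdots$ be the nonzero Neumann eigenvalues of $-\Delta$ on $\cX$, with orthonormal eigenfunctions $e_j$. Define two feature maps with values in $\ell^2$,
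\[
\Phi^\lo(x)=\big(e^{-t\lambda_j}\lambda_j^{-1/2}e_j(x)\big)_{\lambda_j\le\Lambda},\qquad
\Phi^\hi(x)=\big(e^{-t\lambda_j}\lambda_j^{-1/2}e_j(x)\big)_{\lambda_j>\Lambda}.
\]
For either map $\Phi$, write $\Phi(s)=\int\Phi\,ds$ for a signed measure $s$, and set $G(x,x')=\langle\Phi(x),\Phi(x')\rangle$ and $M=\sup_xG(x,x)$. Summing over ordered pairs $i\ne j$ in the second block, compute
\begin{gather}
\hat Q=\frac{\sum_{i\ne j}\langle\Phi(X_i)-\Phi(\hat f),\Phi(X_j)-\Phi(\hat f)\rangle}{m(m-1)},\qquad
\hat V=\frac{\sum_{i\ne j}G(X_i,X_j)^2}{m(m-1)},\nonumber\\
U=2\hat Q+\frac{16\sqrt{\hat V}}{\beta m}+\frac{64M}{(\beta m)^2}.\label{eq:U}
\end{gather}

\begin{lemma}\label{lem:U}
Let $\mu$ be arbitrary, and put $Q=\|\Phi(\mu-\hat f)\|^2$ and $V=\iint G^2\,d\mu\,d\mu$. Conditionally on the first block,
\[
\PP(Q\le U)\ge1-2\beta,\qquad\EE|U|\le C\Big(Q+\frac{\sqrt V}{\beta m}+\frac M{(\beta m)^2}\Big).
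\]
\end{lemma}

\paragraph{The set.} Let $\mu_m$ be the empirical measure of the second block. Define $\cC_\cX$ to be the set of probability measures $\mu'$ on $\cX$ such that
\begin{enumerate}
\item[(C1)] $\|\Phi^\lo(\mu'-\hat f)\|^2\le U^\lo$ and $\|\Phi^\hi(\mu'-\hat f)\|^2\le U^\hi$;
\item[(C2)] $\sum_{x\in A}\big(\mu_m\{x\}-\mu'\{x\}\big)_+\le\beta^{-1}\sqrt{|A|/m}$;
\item[(C3)] if $\mu_m(A)=1$, then $\mu'(A)\ge1-1/(\beta m)$.
\end{enumerate}
The last two conditions are almost surely vacuous when $\mu$ has no atoms. Put $\cC=\cC_\cX\times\cC_\cY$.

\begin{proposition}\label{prop:cover}
For all $\mu$ and $\nu$, $\PP_{\mu,\nu}((\mu,\nu)\in\cC)\ge1-12\beta$.
\end{proposition}

At a smooth truth, every member of the set has the form required by Theorem~\ref{thm:expansion}. Define
\[
\rho_n=\begin{cases}
n^{-1/2}\Lambda^{-1/8}&d\le3,\\
n^{-1/2}(\log n)^{1/4}&d=4,\\
n^{-2/d}&d\ge5 .
\end{cases}
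\]

\begin{theorem}\label{thm:shape}
Let $\mu$ have a smooth positive density $f$, and let $1/\log n\le\tau\le1/4$. There are random variables $\hat\epsilon=O_p(\tau^{-2}n^{-9/20})$ and $\hat\rho=O_p(\tau^{-2}\rho_n)$ such that, with probability tending to one, every $\mu'\in\cC_\cX$ admits a smooth $\delta$ with
\[
\int\delta=0,\qquad\|\delta\|_{C^1}\le\hat\epsilon,\qquad W_2(\mu',f+\delta)\le\hat\rho .
\]
\end{theorem}
For $d\le3$, the rough part is smaller than $n^{-1/2}$. Treating the two frequency ranges separately is what makes this possible, and it is the source of efficiency for functionals of order $1$.

\section{Debiasing and honest confidence intervals}\label{sec:interval}
Let $\cK$ be the set of plans that are optimal for some pair in $\cC$. If $\cC$ is empty, we report the empty interval. Otherwise, for continuous $a$ and $b$, let $R_-(a,b)$ and $R_+(a,b)$ be the infimum and supremum of $\int(\eta-a\oplus b)\,d\pi'$ over $\pi'\in\cK$. Define
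\begin{gather*}
\bar\sigma^2(a,b)=\sup_{(\mu',\nu')\in\cC}\big(\Var_{\mu'}a+\Var_{\nu'}b\big),\qquad
\omega(a,b)=\frac{q_{(1-\tau)\alpha}\,\bar\sigma(a,b)}{\sqrt{n'}}+\frac{2(\|a\|_\infty+\|b\|_\infty)}{\beta n'},\\
\Delta(a,b)=R_+(a,b)-R_-(a,b),\qquad L(a,b)=\Delta(a,b)+2\omega(a,b).
\end{gather*}
The function $L$ is continuous in the uniform norm and depends only on the first two blocks. Let $(\hat a,\hat b)$ be the first element of a fixed countable dense family with $L(\hat a,\hat b)<\inf L+1/n$. Our interval is
\begin{equation}\label{eq:I}
I_n=\frac1{n'}\sum_{i>2m}\big(\hat a(X_i)+\hat b(Y_i)\big)+\big[R_-(\hat a,\hat b)-\omega(\hat a,\hat b),\ R_+(\hat a,\hat b)+\omega(\hat a,\hat b)\big].
\end{equation}
The sets $\cC$ and $\cK$ are weakly compact and are defined by Borel conditions in the data, so these quantities are measurable.

\begin{theorem}[Honesty]\label{thm:honest}
For every choice of $\tau$, the interval $I_n$ is honest.
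\end{theorem}

\begin{theorem}[Length]\label{thm:length}
Take $\tau=1/4$. At every finite pair, $|I_n|=O_p(n^{-1/2})$. At every regular pair,
\[
|I_n|=O_p\big(n^{-1/2}\vee n^{-2k/d}\big),
\]
except that the bound is $O_p(n^{-1/2}(\log n)^{1/4})$ when $k=1$ and $d=4$.
\end{theorem}

Spending a vanishing fraction of the data on the confidence set recovers the exact Gaussian constant. The proof of Theorem~\ref{thm:length} shows that this inflates the bounds above by at most $(\log n)^4$.

\begin{theorem}[Efficiency]\label{thm:gauss}
Take $\tau=\min\{1/4,1/\log n\}$. Then $I_n$ is efficient Gaussian at every regular pair with $d<4k$ and $\sigma>0$, and at every non-degenerate finite pair with $\sigma>0$. In particular, its midpoint $\hat\theta_n$ satisfies
\[
\sqrt n(\hat\theta_n-\theta^\star)\overset d\to\mathcal N(0,\sigma^2).
\]
\end{theorem}

\begin{remark}[Known source]
If $\mu$ is known, we may take $\cC_\cX=\{\mu\}$. The second bound of Theorem~\ref{thm:expansion} then gives length $O_p(n^{-1/2}\vee n^{-4/d})$ at regular pairs for \emph{every} smooth $\eta$. The slower rate for $k=1$ is thus a two-sample phenomenon.
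\end{remark}

\begin{remark}[A closed form]\label{rem:closed}
Honesty is preserved if $(\hat a,\hat b)$ is any function of the first two blocks and $R_\pm,\bar\sigma$ are replaced by outer bounds. Suppose that $\eta=c=|x-y|^2$, the domains are convex, and the pilots $\hat f,\hat g$ are positive. The constants in~\eqref{eq:rho} below are then explicit, and every $\mu'\in\cC_\cX$ satisfies
\[
W_2(\mu',\hat f)\le r_\cX:=\sqrt{2dt}+2(\min\hat f)^{-1/2}\Big(\sqrt t\,\|\hat f\|_{L^2}+\sqrt{U^\lo+U^\hi}\Big).
\]
Let $\hat a,\hat b$ be the Kantorovich potentials between the pilots, and suppose that their Brenier map $\hat T$ and its inverse are $\ell$-Lipschitz. Since $0\le c-\hat a\oplus\hat b\le\ell|y-\hat Tx|^2$, we may use $R_-=0$ and $R_+=\ell(\ell r_\cX+r_\cY)^2$. Also, $\sqrt{\Var_{\mu'}\hat a}\le\sqrt{\Var_{\hat f}\hat a}+\mathrm{Lip}(\hat a)\,r_\cX$, and likewise for $\hat b$. This gives an honest interval for $W_2^2(\mu,\nu)$ with no optimization over $\cC$.
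\end{remark}

\section{Lower bounds}\label{sec:lower}
We first extend the rotating cloud to an arbitrary regular pair. The rotation is replaced by a flow that preserves $\mu$.

\begin{proposition}\label{prop:lock}
Let $(\mu,\nu)$ be regular and $d>2k$. If $k=2$, assume $B\not\equiv0$. There are $c_0>0$ and couplings $\gamma_N$ of $\mu$ and $\nu$ such that, with probability tending to one as $N\to\infty$, the pair $(\mu^N,\nu^N)$ drawn from $\gamma_N$ as in Proposition~\ref{prop:birthday} satisfies
\[
|\theta(\pi)-\theta^\star|\ge c_0N^{-k/d}\qquad\text{for all }\pi\in\Pi^\star(\mu^N,\nu^N).
\]
\end{proposition}

The resulting bound holds at each fixed regular pair. It applies even to an interval designed with knowledge of that pair.

\begin{theorem}\label{thm:lower}
Let $(\mu,\nu)$ be regular with $\sigma>0$. If $k=2$, assume $B\not\equiv0$.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there is $c_1>0$ such that every sequence of honest intervals $J_n$ satisfies
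\[
\liminf_{n\to\infty}\PP_{\mu,\nu}\Big(|J_n|\ge c_1\big(n^{-1/2}\vee n^{-2k/d}\big)\Big)\ge1-2\alpha-\varepsilon .
\]
\item[(ii)] If $d\ge4k$, no sequence of honest intervals is efficient Gaussian at $(\mu,\nu)$.
\end{enumerate}
\end{theorem}

The same arguments determine the size of confidence sets for the whole plan.

\begin{corollary}\label{cor:plan}
Let $d\ge5$ and $\tau=1/4$. For all marginals, $\cK$ contains $\Pi^\star(\mu,\nu)$ with probability at least $1-\alpha$. At every regular pair its $W_2$-diameter is $O_p(n^{-2/d})$. This order is optimal, in the sense of Theorem~\ref{thm:lower}(i), among all sets with this coverage property.
\end{corollary}

\section{Conclusion}
Inference for optimal transport does not require the statistician to assume that the marginals are discrete, smooth or non-degenerate. One interval is valid in all cases, and at regular pairs it is as short as the hidden discrete problems of Section~\ref{sec:hidden} allow, apart from one logarithmic factor.

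Several questions remain. We do not know whether the factor $(\log n)^{1/4}$ for $k=1$, $d=4$ can be removed. Our length bounds for continuous marginals assume smooth densities that fill the known domains, and we have not sought the minimal smoothness. They do not cover discontinuous test functions, such as the indicators that define the colocalization curve. Finally, we have not studied the cost of computing~\eqref{eq:I}; closed forms like that of Remark~\ref{rem:closed} for general $\eta$ would be useful in practice.

\appendix

\section{Preliminaries}
\subsection{Heat semigroup and negative Sobolev norms}
Let $P_t$ be the Neumann heat semigroup on $\cX$. For $t\le1$, its kernel is at most $Ct^{-d/2}\exp(-|x-x'|^2/(Ct))$ \citep[Chapter~3]{davies89}. It follows that, for every probability measure $\mu'$ and every $s\ge1$,
\begin{equation}\label{eq:heat}
W_2(\mu',P_t\mu')\le C\sqrt t,\qquad\sup_x\sum_{\lambda_j\le s}e_j(x)^2\le Cs^{d/2},\qquad\#\{j:\lambda_j\le s\}\le Cs^{d/2}.
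\end{equation}
The second bound comes from the kernel on the diagonal at time $1/s$, and the third from integrating the second. On a convex domain, It\^o's formula for reflected Brownian motion gives the first bound with $C=\sqrt{2d}$. By Sobolev embedding and elliptic regularity, every $\delta$ in the span of $\{e_j:\lambda_j\le\Lambda\}$ satisfies
\begin{equation}\label{eq:bernstein}
\|\delta\|_{C^1}\le C\|\delta\|_{H^{2d}}\le C\Lambda^d\|\delta\|_{L^2}.
\end{equation}
For a function $h$ with integral zero, let
\[
\|h\|_{-1}=\Big(\sum_j\lambda_j^{-1}\langle h,e_j\rangle^2\Big)^{1/2}=\sup\Big\{\int h\varphi:\|\nabla\varphi\|_{L^2}\le1\Big\}.
\]
If $p$ and $p'$ are probability densities on $\cX$, then \citep{peyre18}
\begin{equation}\label{eq:peyre}
W_2(p,p')\le2(\inf p)^{-1/2}\|p'-p\|_{-1}.
\end{equation}

\subsection{Normal approximation and linear programs}
If $\Xi_1,\dots,\Xi_n$ are i.i.d.\ and centered with variance $s^2>0$, there is a coupling with $Z\sim\mathcal N(0,1)$ such that \citep{goldstein10}
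\begin{equation}\label{eq:be}
\EE\Big|n^{-1/2}\sum_i\Xi_i-sZ\Big|\le\frac{\EE|\Xi_1|^3}{s^2\sqrt n}\le\frac{\|\Xi_1\|_\infty}{\sqrt n}.
\end{equation}
For a finite linear program with fixed cost and constraint matrix, the solution set is Lipschitz in Hausdorff distance as a function of the right-hand side, wherever it is nonempty \citep{ms87}. We also use the fact that the restriction of an optimal plan to a Borel set is optimal between its own marginals.

\section{Proof of main theorems}
\subsection{Expansion of the plan: proof of Theorem~\ref{thm:expansion}}
Pull the second marginal back by $T$. This changes $W_2$ distances and $C^1$ norms by bounded factors. We may therefore assume that $\cY=\cX$, $T=\mathrm{id}$ and $g=f$. Since $c-D$ is separable, $\pi'$ is optimal for $D$. Write $w=z-x$, and take $\epsilon_0$ small enough that $f+\delta_i\ge f/2$.

\textbf{Step 1: a competitor.} Let $u$ solve
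\[
-\dv(fv)=\delta_2-\delta_1,\qquad v=H^{-1}\nabla u\ \text{ tangent to }\partial\cX,\qquad\int u=0 .
\]
The Schauder estimate for the Neumann problem gives $\|u\|_{C^2}+\|v\|_{C^1}\le C\epsilon$. The flow $(\Psi_s)_{0\le s\le1}$ of $v$ preserves $\cX$ and satisfies $|\Psi_1(x)-x-v(x)|\le C\epsilon^2$. Its Jacobian is $1+O(\epsilon)$, so the density $p_s$ of $(\Psi_s)_\#(f+\delta_1)$ obeys $\|p_s-f\|_\infty\le C\epsilon$. For smooth $\varphi$, the continuity equation and the equation for $u$ give
\[
\int\varphi\,(p_1-f-\delta_2)=\int_0^1\!\!\int(p_s-f)\,v\cdot\nabla\varphi\,dx\,ds\le C\epsilon^2\|\nabla\varphi\|_{L^2}.
\]
By~\eqref{eq:peyre}, $W_2(p_1,f+\delta_2)\le C\epsilon^2$. Now glue couplings along the chain
\[
\mu'\ \longrightarrow\ f+\delta_1\ \overset{\Psi_1}\longrightarrow\ p_1\ \longrightarrow\ f+\delta_2\ \longright\arrow\ \nu',
\]
using $W_2$-optimal couplings for the unlabeled arrows. As $v$ is Lipschitz, we obtain a coupling $\gamma$ of $\mu'$ and $\nu'$ with
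\begin{equation}\label{eq:comp}
\|w-v(x)\|_{L^2(\gamma)}\le C(\rho+\epsilon^2).
\end{equation}

\textbf{Step 2: corrected potentials.} Define
\[
D_1(x,z)=D(x,z)-u(z)+u(x)+\tfrac12v(x)^\top H(x)v(x).
\]
The plan $\pi'$ is optimal for $D_1$. By~\eqref{eq:D} and the identity $Hv=\nabla u$,
\[
D_1(x,z)=\tfrac12(w-v)^\top H(w-v)+O(|w|^3+\epsilon|w|^2),
\]
where $v$ and $H$ are evaluated at $x$. We claim that, if $\epsilon_0$ is small,
\begin{equation}\label{eq:D1}
C^{-1}|w-v|^2-C\epsilon^3\le D_1\le C|w-v|^2+C\epsilon^3\qquad\text{on }\cX\times\cX .
\end{equation}
Since $|v|\le C\epsilon$, the error term is at most $C(|w|+\epsilon)|w-v|^2+C\epsilon^3$. This gives the upper bound. It also gives the lower bound when $|w|\le r_0$, for a small fixed $r_0$. When $|w|>r_0$ and $\epsilon_0$ is small compared with $r_0$, we have $D_1\ge C^{-1}|w|^2-C\epsilon|w|\ge C^{-1}|w-v|^2$, which proves the claim.

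Comparing $\pi'$ with $\gamma$ and using~\eqref{eq:comp} and~\eqref{eq:D1}, we find
\begin{equation}\label{eq:w}
\|w-v\|_{L^2(\pi')}\le C(\rho+\epsilon^{3/2}),\qquad\|w\|_{L^2(\pi')}\le C(\rho+\epsilon).
\end{equation}
By~\eqref{eq:peyre}, $W_2(\mu',\mu)\le C(\rho+\epsilon)$. Together with~\eqref{eq:w}, this yields $W_2(\pi',\pi^\star)\le C(\rho+\epsilon)$.

\textbf{Step 3: the remainder.} By~\eqref{eq:eta} and~\eqref{eq:w},
\[
\int(\eta-a^\star\oplus b^\star)\,d\pi'=\int\xi^\top Hw\,d\pi'+O(\rho^2+\epsilon^2).
\]
This settles the case $k=2$. In general,~\eqref{eq:w} gives
\[
\int\xi^\top Hw\,d\pi'=\int\xi\cdot\nabla u\,d\mu'+O(\rho+\epsilon^{3/2}).
\]
The function $\xi\cdot\nabla u$ is $C\epsilon$-Lipschitz, and its integral against $\mu$ vanishes by~\eqref{eq:helmholtz}. Its integral against $\mu'$ is therefore $O(\epsilon(\rho+\epsilon))$. This proves the general bound, since we may assume $\rho\le C$.

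Finally, suppose $\mu'=\mu$. The flow $F_s$ of $\xi$ preserves $\mu$, so $s\mapsto\int D(F_sx,z)\,d\pi'$ is minimized at $s=0$. Hence $\int\xi\cdot\nabla_xD\,d\pi'=0$. Since $\nabla_xD=-Hw+O(|w|^2)$, we get $\int\xi^\top Hw\,d\pi'=O(\rho^2+\epsilon^2)$. \qed

\subsection{The confidence set: proofs for Section~\ref{sec:set}}
\begin{proof}[Proof of Lemma~\ref{lem:U}]
Let $\Sigma$ be the covariance operator of $\Phi(X)$ for $X\sim\mu$. Since $0\preceq\Sigma\preceq\EE\,\Phi(X)\otimes\Phi(X)$, we have $\|\Sigma\|_{\mathrm{op}}\le\|\Sigma\|_{\mathrm{HS}}\le\sqrt V$. Put $s=\sqrt V/m$ and $h=\Phi(\mu-\hat f)$. The statistic $\hat Q$ has mean $Q$, and the Hoeffding decomposition gives
\[
\Var\hat Q=\frac4m\langle h,\Sigma h\rangle+\frac2{m(m-1)}\|\Sigma\|_{\mathrm{HS}}^2\le4sQ+4s^2 .
\]
By Chebyshev's inequality, with probability at least $1-\beta$,
\[
Q-\hat Q\le\sqrt{(4sQ+4s^2)/\beta}\le Q/2+4s/\beta,\qquad\text{and so}\qquad Q\le2\hat Q+\frac{8\sqrt V}{\beta m}.
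\]
Apply the same argument to the feature map $\Phi\otimes\Phi$, whose kernel is $G^2$, with $\hat f$ replaced by $0$. Since $\iint G^4d\mu\,d\mu\le M^2V$, with probability at least $1-\beta$,
\[
V\le2\hat V+\frac{8M\sqrt V}{\beta m}\le2\hat V+\frac V2+\frac{32M^2}{(\beta m)^2}.
\]
Thus $\sqrt V\le2\sqrt{\hat V}+8M/(\beta m)$, and on both events $Q\le U$. The moment bound follows from $\EE|\hat Q|\le Q+\sqrt{4sQ+4s^2}\le2Q+3s$ and $\EE\hat V=V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Condition on the first block. By Lemma~\ref{lem:U}, $\mu$ violates (C1) with probability at most $4\beta$. Since $\EE\sum_{x\in A}|\mu_m\{x\}-\mu\{x\}|\le\sqrt{|A|/m}$, it violates (C2) with probability at most $\beta$. If $\mu(A)<1-1/(\beta m)$, then $\PP(\mu_m(A)=1)\le e^{-1/\beta}\le\beta$, which handles (C3). The same bounds hold for $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
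\textbf{Step 1: the pilot.} The polynomial space has dimension at most $C\Lambda^{1/2}$. By Jackson's theorem, its distance to the smooth function $f$ decays faster than any power of $n$. Hence
\[
\EE\|\hat f-f\|_{L^2}^2\le C\Lambda^{1/2}/(\tau n).
\]
It follows that $Q^\lo\le\lambda_1^{-1}\|\hat f-f\|^2_{L^2}=O_p(\Lambda^{1/2}/(\tau n))$ and $Q^\hi\le\Lambda^{-1}\|\hat f-f\|_{L^2}^2=O_p(\Lambda^{-1/2}/(\tau n))$.

\textbf{Step 2: the certificates.} Since $f$ is bounded, $V\le C\sum_je^{-4t\lambda_j}\lambda_j^{-2}$, where the sum runs over the relevant range of $j$. Summing~\eqref{eq:heat} over dyadic ranges of eigenvalues gives $V^\lo+M^\lo\le C\Lambda^{d/2}$ and
\[
V^\hi\le C\begin{cases}\Lambda^{-1/2}&d\le3,\\ \log n&d=4,\\ t^{2-d/2}&d\ge5,\end{cases}
\qquad
M^\hi\le C\begin{cases}\log n&d\le2,\\ t^{1-d/2}&d\ge3.\end{cases}
\]
Since $t^{-d/4}=n$, in every dimension $t+\sqrt{V^\hi}/n+M^\hi/n^2\le C\rho_n^2$. As $\beta m\ge\tau^2\alpha n/13$, Lemma~\ref{lem:U} gives
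\[
|U^\lo|+Q^\lo=O_p(\tau^{-4}\Lambda^{d/2}/n),\qquad|U^\hi|+Q^\hi=O_p(\tau^{-4}\rho_n^2).
\]
By (C1) and the triangle inequality, the same bounds hold for $\|\Phi^\lo(\mu'-\mu)\|^2$ and $\|\Phi^\hi(\mu'-\mu)\|^2$, uniformly over $\mu'\in\cC_\cX$.

\textbf{Step 3: the decomposition.} Given $\mu'\in\cC_\cX$, let
\[
\delta=\sum_{\lambda_j\le\Lambda}e^{-t\lambda_j}\Big(\int e_j\,d(\mu'-\mu)\Big)e_j .
\]
Then $\|\delta\|_{L^2}\le\Lambda^{1/2}\|\Phi^\lo(\mu'-\mu)\|$. By~\eqref{eq:bernstein},
\[
\|\delta\|_{C^1}=O_p(\tau^{-2}\Lambda^{d+1/2+d/4}n^{-1/2})=O_p(\tau^{-2}n^{-9/20}),
\]
because $d+1/2+d/4\le2d$ and $\Lambda^{2d}=n^{1/20}$. In particular, with probability tending to one, $f+\delta\ge f/2$ for all $\mu'\in\cC_\cX$.

The function $P_t\mu'-f-\delta$ is the sum of $P_tf-f$ and the high-frequency part of $P_t(\mu'-\mu)$. Their $\|\cdot\|_{-1}$ norms are at most $\sqrt t\|f\|_{L^2}$ and $\|\Phi^\hi(\mu'-\mu)\|$, respectively. So~\eqref{eq:heat} and~\eqref{eq:peyre} give
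\begin{equation}\label{eq:rho}
W_2(\mu',f+\delta)\le C\sqrt t+2\big(\inf(f+\delta)\big)^{-1/2}\big(\sqrt t\|f\|_{L^2}+\|\Phi^\hi(\mu'-\mu)\|\big).
\end{equation}
The right side is $O_p(\tau^{-2}\rho_n)$, uniformly over $\mu'$.
\end{proof}

\subsection{The interval: proofs for Section~\ref{sec:interval}}
\begin{proof}[Proof of Theorem~\ref{thm:honest}]
Condition on the first two blocks, and suppose that $(\mu,\nu)\in\cC$. The variables
\[
\Xi_i=\hat a(X_i)+\hat b(Y_i)-\int\hat a\,d\mu-\int\hat b\,d\nu,\qquad i>2m,
\]
are i.i.d.\ and centered. They have variance at most $\bar\sigma^2(\hat a,\hat b)$ and are bounded by $2(\|\hat a\|_\infty+\|\hat b\|_\infty)$. By~\eqref{eq:be} and Markov's inequality, their average exceeds $\omega(\hat a,\hat b)$ in absolute value with probability at most $(1-\tau)\alpha+\beta$. Outside this event,~\eqref{eq:split} shows that $\theta(\pi)\in I_n$ for every $\pi\in\Pi^\star(\mu,\nu)$. By Proposition~\ref{prop:cover}, the total error probability is at most $(1-\tau)\alpha+13\beta=\alpha$.
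\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
We allow $1/\log n\le\tau\le1/4$, and may assume that $\cC$ is nonempty. For any fixed $(a,b)$, we have $|I_n|\le L(a,b)+1/n$ and $\omega(a,b)=O(n^{-1/2})$. It suffices to bound $\Delta(a,b)$ for one choice of $(a,b)$.

\textbf{Regular pairs.} Theorems~\ref{thm:expansion} and~\ref{thm:shape} give
\begin{equation}\label{eq:Delta}
\Delta(a^\star,b^\star)=O_p\big(\tau^{-4}(\rho_n^k+n^{-2/3})\big),
\end{equation}
since $n^{-(9/20)(3/2)}\le n^{-2/3}$. The claim follows from the definition of $\rho_n$.

\textbf{Finite pairs.} With probability tending to one, the first blocks contain the whole supports $A$ and $A'$ of $\mu$ and $\nu$. Then $\mu_m(A)=1$, and (C2) bounds the total variation distance between $\mu'$ and $\mu_m$. Uniformly over $\cC$, therefore, $\mu'$ and $\nu'$ are within $O_p(\tau^{-3/2}n^{-1/2})$ of $\mu$ and $\nu$ in total variation.

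Let $\pi'\in\cK$, and let $\pi''$ be its restriction to $A\times A'$. By (C3), $\pi'-\pi''$ has mass at most $2/(\beta m)$. The measure $\pi''$ solves the transport problem on $A\times A'$ for its own marginals. By Lipschitz continuity of the solution set and uniqueness of $\pi^\star$,
\begin{equation}\label{eq:finite}
\sup_{\pi'\in\cK}\|\pi'-\pi^\star\|_{\mathrm{TV}}=O_p(\tau^{-3/2}n^{-1/2}).
\end{equation}
Hence $\Delta(0,0)=O_p(\tau^{-3/2}n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Since $\beta\to0$, the true pair belongs to $\cC$ with probability tending to one.

\textbf{Step 1: the true influence functions.} We claim that
\begin{equation}\label{eq:oracle}
\Delta(a^\star,b^\star)=o_p(n^{-1/2}),\qquad\bar\sigma(a^\star,b^\star)\overset p\to\sigma .
\end{equation}
The second statement holds because $\cC$ shrinks to the true pair, by Theorem~\ref{thm:shape} or~\eqref{eq:finite}. At a regular pair with $d<4k$, the quantity $\rho_n^k$ is smaller than $n^{-1/2}$ by a power of $n$, so the first statement follows from~\eqref{eq:Delta}.

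At a non-degenerate finite pair, complementary slackness on the spanning tree determines the dual solution up to an additive constant. All reduced costs off the tree are positive, since otherwise a pivot would produce a second optimal plan. By~\eqref{eq:finite}, with probability tending to one, every restriction $\pi''$ is positive on the tree. It then has the same dual solution, and so vanishes off the tree. As $\eta=a^\star\oplus b^\star$ on the tree, $\Delta(a^\star,b^\star)=O_p(1/(\beta m))=o_p(n^{-1/2})$. This proves~\eqref{eq:oracle}.

By the choice of $(\hat a,\hat b)$, we conclude that
\begin{equation}\label{eq:Lhat}
\sqrt n\,L(\hat a,\hat b)\le2q_\alpha\sigma+o_p(1),\qquad\text{and hence}\qquad\bar\sigma(\hat a,\hat b)\le\sigma+o_p(1).
\end{equation}

\textbf{Step 2: the selected functions.} Let $a_0,b_0$ be the centered versions of $a^\star,b^\star$. For fixed $s>0$, define
\begin{equation}\label{eq:local}
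\mu_s=(1+sa_0/\sqrt n)\,\mu,\qquad\nu_s=(1+sb_0/\sqrt n)\,\nu .
\end{equation}
The laws $\PP_{\mu_s,\nu_s}$ and $\PP_{\mu,\nu}$ are mutually contiguous. By Proposition~\ref{prop:cover}, $(\mu_s,\nu_s)\in\cC$ with probability tending to one under the first law, and hence under the second.

On this event, evaluate $\int(\eta-a\oplus b)\,d\pi'$ at optimal plans for $(\mu_s,\nu_s)$ and $(\mu,\nu)$, once with $(a,b)=(\hat a,\hat b)$ and once with $(a^\star,b^\star)$. Subtracting cancels $\eta$ and gives
\[
\frac s{\sqrt n}\,|\Gamma-\sigma^2|\le\Delta(\hat a,\hat b)+\Delta(a^\star,b^\star),\qquad\Gamma:=\Cov_\mu(\hat a,a^\star)+\Cov_\nu(\hat b,b^\star).
\]
By~\eqref{eq:oracle} and~\eqref{eq:Lhat}, $|\Gamma-\sigma^2|\le2q_\alpha\sigma/s+o_p(1)$. Since $s$ is arbitrary, $\Gamma\to\sigma^2$ in probability. Therefore
\begin{equation}\label{eq:L2}
\Var_\mu(\hat a-a^\star)+\Var_\nu(\hat b-b^\star)\le\bar\sigma^2(\hat a,\hat b)-2\Gamma+\sigma^2\le o_p(1).
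\end{equation}

\textbf{Step 3: the endpoints.} By~\eqref{eq:L2}, $\bar\sigma(\hat a,\hat b)\ge\sigma-o_p(1)$. Then~\eqref{eq:Lhat} forces $\sqrt n\,\omega(\hat a,\hat b)\to q_\alpha\sigma$ and $\sqrt n\,\Delta(\hat a,\hat b)\to0$ in probability. Both $R_\pm(\hat a,\hat b)$ thus equal $\theta^\star-\int\hat a\,d\mu-\int\hat b\,d\nu+o_p(n^{-1/2})$. By~\eqref{eq:L2}, the independence of the third block, and $n'/n\to1$, the average of the $\Xi_i$ equals $n^{-1/2}S_n+o_p(n^{-1/2})$. Substituting in~\eqref{eq:I} completes the proof.
\end{proof}

\subsection{Lower bounds: proofs for Section~\ref{sec:lower}}
\begin{proof}[Proof of Proposition~\ref{prop:lock}]
As before, pull back by $T$ so that $T=\mathrm{id}$ and $\nu=\mu$. Let $r=\eta-a^\star\oplus b^\star$, so that $|r(x,z)|\le C|z-x|^k$.

\textbf{Step 1: the flow.} We choose a smooth vector field $\chi$, tangent to $\partial\cX$, with $\dv(f\chi)=0$. If $k=1$, take $\chi=\xi$ and put $\kappa_0=\int\xi^\top H\xi\,d\mu>0$.

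If $k=2$, we need $\kappa_0=\frac12\int\chi^\top B\chi\,d\mu$ to be nonzero. Since $B\not\equiv0$, we can choose orthonormal coordinates in which $B_{11}$ has a strict sign on some interior ball. Let $\varphi\not\equiv0$ be smooth and supported in that ball, and define
\[
F(x)=K^{-1}\varphi(x)\sin(Kx_2),\qquad f\chi=(\partial_2F,-\partial_1F,0,\dots,0).
\]
As $K\to\infty$, $\kappa_0\to\frac14\int\varphi^2B_{11}/f\ne0$, so a large $K$ works.

In both cases the flow $F_h$ of $\chi$ preserves $\mu$. Let $h=\varepsilon N^{-1/d}$, for a small constant $\varepsilon$ chosen below, and let $\gamma_N=(\mathrm{id},F_h)_\#\mu$. Denote the $N$ pairs drawn from $\gamma_N$ by $(x_i,z_i)$, and their empirical measure by $\pi^0$. By~\eqref{eq:eta} and the law of large numbers,
\begin{equation}\label{eq:diag}
\int r\,d\pi^0=h^k(\kappa_0+o_p(1)).
\end{equation}

\textbf{Step 2: locking.} Let $\pi=(\pi_{ij})$ be any optimal plan between $\mu^N$ and $\nu^N$, and let $p=\sum_{i\ne j}\pi_{ij}$ be its off-diagonal mass. Comparing $\pi$ with $\pi^0$ gives
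\[
\sum_{i\ne j}\pi_{ij}D(x_i,z_j)\le\sum_i\Big(\frac1N-\pi_{ii}\Big)D(x_i,z_i)\le Ch^2p ,
\]
and hence
\begin{equation}\label{eq:off}
\sum_{i\ne j}\pi_{ij}|z_j-x_i|^2\le Ch^2p .
\end{equation}
By Markov's inequality, there is a constant $C_1$, independent of $\varepsilon$ and $N$, such that at least half of the off-diagonal mass lies on pairs with $|z_j-x_i|\le C_1h$. Let $\mathcal N_h$ count the ordered pairs $i\ne j$ with this property. Since $\pi_{ij}\le1/N$, we get $p\le2\mathcal N_h/N$.

Given either of its two points, a pair is counted with probability at most $Ch^d=C\varepsilon^d/N$. Thus $\EE\mathcal N_h\le C\varepsilon^dN$ and $\Var\mathcal N_h\le CN$. With probability tending to one, $p\le C\varepsilon^d$ simultaneously for all optimal plans.

\textbf{Step 3: the functional.} By~\eqref{eq:off}, together with the Cauchy--Schwarz inequality when $k=1$,
\[
\Big|\int r\,d(\pi-\pi^0)\Big|\le Ch^kp+C\sum_{i\ne j}\pi_{ij}|z_j-x_i|^k\le Ch^kp\le C\varepsilon^dh^k .
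\]
Fix $\varepsilon$ so that $C\varepsilon^d\le|\kappa_0|/4$. Finally,
\[
\theta(\pi)-\theta^\star=\int a^\star d(\mu^N-\mu)+\int b^\star d(\nu^N-\nu)+\int r\,d\pi .
\]
The first two terms are $O_p(N^{-1/2})$, which is $o_p(h^k)$ because $d>2k$. Together with~\eqref{eq:diag}, this proves the claim with $c_0=|\kappa_0|\varepsilon^k/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\textbf{(i)} Suppose first that $d<4k$. Consider the pair~\eqref{eq:local} with $s$ small. Its data law is within $Cs$ of $\PP_{\mu,\nu}$ in total variation, by the tensorization of Hellinger distance. Theorem~\ref{thm:expansion}, with $\rho=0$ and $\epsilon=Cs/\sqrt n$, shows that its optimal plans satisfy $\theta=\theta^\star+s\sigma^2/\sqrt n+O(n^{-3/4})$. Under $\PP_{\mu,\nu}$, an honest interval contains both such a value and $\theta^\star$ with probability at least $1-2\alpha-Cs$. Choosing $Cs\le\varepsilon$ proves the claim.

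Suppose now that $d\ge4k$. Let $N=\lceil Kn^2\rceil$, and let $\bar\PP$ be the mixture of Proposition~\ref{prop:birthday} for the coupling $\gamma_N$. Apply honesty to each realization of $(\mu^N,\nu^N)$. By Proposition~\ref{prop:lock}, $J_n$ contains a point at distance at least $c_0N^{-k/d}$ from $\theta^\star$ with $\bar\PP$-probability at least $1-\alpha-o(1)$. Under $\PP_{\mu,\nu}$, this event has probability at least $1-\alpha-2/K-o(1)$, and $\theta^\star\in J_n$ with probability at least $1-\alpha$. Take $K=2/\varepsilon$.

\textbf{(ii)} For $d>4k$, the claim follows from (i). Let $d=4k$, and suppose that $J_n$ is honest and efficient Gaussian. Keep $N$ and $\bar\PP$ as above, and let $\theta^N$ be the smallest value of $\theta$ on $\Pi^\star(\mu^N,\nu^N)$. By Proposition~\ref{prop:lock}, $\sqrt n|\theta^N-\theta^\star|\ge c_0K^{-1/4}-o_p(1)$.

Fix $\varepsilon'>0$. The event that an endpoint of $J_n$ differs from $\theta^\star+n^{-1/2}(S_n\pm q_\alpha\sigma)$ by more than $\varepsilon'n^{-1/2}$ has $\bar\PP$-probability at most $2/K+o(1)$. Honesty therefore gives, with probabilities taken jointly over $(\mu^N,\nu^N)$ and the data,
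\[
1-\alpha\le\PP\big(|S_n-\sqrt n(\theta^N-\theta^\star)|\le q_\alpha\sigma+\varepsilon'\big)+2/K+o(1).
\]
Given $(\mu^N,\nu^N)$, the statistic $S_n$ is a normalized sum of bounded i.i.d.\ variables. Its conditional mean is $O_p(\sqrt{n/N})=o_p(1)$, and its conditional variance is $\sigma^2+o_p(1)$. Its conditional distribution function thus converges uniformly, in probability, to that of $\sigma Z$. The function $y\mapsto\PP(|\sigma Z-y|\le q)$ decreases in $|y|$. Letting $n\to\infty$ and then $\varepsilon'\to0$, we obtain
\[
1-\alpha\le\PP\big(|Z-c_0K^{-1/4}/\sigma|\le q_\alpha\big)+2/K .
\]
As $y\to0$, $\PP(|Z-y|\le q_\alpha)=1-\alpha-c_2y^2+O(y^4)$ for some $c_2>0$. The right side above is therefore $1-\alpha-c_2c_0^2\sigma^{-2}K^{-1/2}+O(K^{-1})$. Since $c_0$ does not depend on $K$, this is less than $1-\alpha$ for large $K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plan}]
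Coverage follows from Proposition~\ref{prop:cover}. By Theorems~\ref{thm:expansion} and~\ref{thm:shape}, the diameter is $O_p(n^{-2/d}+n^{-9/20})$, which is $O_p(n^{-2/d})$ for $d\ge5$.

For the lower bound, every measure with at most $N$ atoms is at $W_2$-distance at least $C^{-1}N^{-1/d}$ from $\mu$, because $f$ is bounded. Every plan in $\Pi^\star(\mu^N,\nu^N)$ is thus at least this far from $\pi^\star$. Now argue as in the proof of Theorem~\ref{thm:lower}(i), with $\gamma=\pi^\star$ and $N=\lceil Kn^2\rceil$.
\end{proof}

\end{document}
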